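\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbf E}\def\PP{\mathbb P}
\def\sL{\mathscr L}\def\sC{\mathscr C}\def\sA{\mathscr A}\def\sY{\mathscr Y}
\def\cG{\mathcal G}\def\cE{\mathcal E}\def\cH{\mathcal H}\def\cF{\mathcal F}
\def\sK{\mathsf K}\def\sT{\mathsf T}\def\sM{\mathsf M}
\def\p{\partial}\def\eps{\varepsilon}\def\dif{\mathrm d}
\def\dist{\operatorname{dist}}
\def\nor{|\mspace{-3mu}|\mspace{-3mu}|}
\def\le{\leqslant}\def\ge{\geqslant}
\allowdisplaybreaks

\begin{document}

\title[The Stroock--Varadhan theorem for infinite systems]{The Stroock--Varadhan theorem for infinite systems of interacting diffusions}
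\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove weak existence and uniqueness in law, from every initial configuration, for the system
$$
\dif X^i_t=b_i(X_t)\dif t+\sqrt{2a_i(X_t)}\,\dif W^i_t,\quad i\in\Z^d,
$$
where the interaction has finite range, the $b_i$ are bounded and measurable, and the $a_i$ are bounded, nondegenerate and uniformly continuous. No rate of continuity is required, and small discontinuities of $a_i$ are allowed.

\bigskip\noindent
\textbf{Keywords}: Martingale problem, interacting diffusions, dimension-free $L^p$-estimates, Krylov's estimate, multiscale analysis.

\medskip\noindent
\textbf{AMS 2020 Mathematics Subject Classification}: 60H10, 60K35, 35R15.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $d\ge1$, and consider the infinite system of stochastic differential equations
\begin{equation}\label{SDE}
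\dif X^i_t=b_i(X_t)\dif t+\sqrt{2a_i(X_t)}\,\dif W^i_t,\quad i\in\Z^d,\qquad X_0=x\in\R^{\Z^d},
\end{equation}
where the $W^i$ are independent standard Brownian motions. For finitely many equations, Stroock and Varadhan \cite{SV} proved that continuity and nondegeneracy of the diffusion matrix imply uniqueness in law, for any bounded measurable drift. Nondegeneracy alone is not enough, by Nadirashvili's example \cite{Na}. We refer to \cite{Kr26} for the present state of the finite dimensional theory.

\medskip

Infinite systems of this type were constructed by Shiga and Shimizu \cite{SS}, Holley and Stroock \cite{HS}, and Leha and Ritter \cite{LR}; see \cite{LRW} for general sparse graphs. When the diffusion coefficient of a site depends on the neighbouring sites, these works need Lipschitz type conditions. For infinite dimensional equations with less regular coefficients, uniqueness was obtained by Cannarsa and Da Prato \cite{CD}, Zambotti \cite{Za}, and Athreya, Bass, Gordina and Perkins \cite{ABP,ABGP,BP04,BP12}. In particular, \cite{ABGP} treats perturbations of Ornstein--Uhlenbeck processes in which each coefficient depends on finitely many nearby coordinates. Recently, Han \cite{Han} proved weak uniqueness for the nondegenerate stochastic heat equation with a H\"older coefficient of any positive order.

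All these results require H\"older continuity. Without a rate of continuity, second derivatives of solutions to the Kolmogorov equation need not be bounded, and they must be estimated in an $L^p$-space. But the laws of different infinite systems are typically mutually singular, so no reference measure is available. As far as we know, it has remained open whether the Stroock--Varadhan theorem holds for \eqref{SDE}, even for a nearest neighbour chain without drift. The aim of this paper is to prove that it does.

\medskip

Fix an integer $r_0\ge1$, and write $i\sim j$ if $|i-j|\le r_0$. Our assumptions are the following.
\begin{enumerate}[{\bf (H1)}]
\item The functions $a_i,b_i$ are Borel and depend only on $(x_j)_{j\sim i}$. For some $c_0\ge1$ and all $i$, we have $c_0^{-1}\le a_i\le c_0$ and $|b_i|\le c_0$.
\item For some $\delta_0>0$ and all $i$, we have $|a_i(y)/a_i(x)-1|\le\eps_0$ whenever $\max_{j\sim i}|x_j-y_j|\le\delta_0$.
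\end{enumerate}
Here $\eps_0=\eps_0(d,r_0)>0$ is the constant of Theorem \ref{Main2} below. Under {\bf (H1)}, condition {\bf (H2)} holds whenever the $a_i$ are uniformly continuous, uniformly in $i$. We give $\R^{\Z^d}$ the product topology.

\begin{definition}
A probability measure on $C(\R_+;\R^{\Z^d})$ is a martingale solution of \eqref{SDE} starting from $x$ if, under it, the canonical process satisfies $X_0=x$ and
$$
f(X_t)-\int_0^t\sum_i(a_i\p_i^2f+b_i\p_if)(X_r)\dif r
$$
is a martingale for every $f\in C_b^2$ depending on finitely many coordinates.
\end{definition}

\begin{theorem}\label{Main1}
Under {\bf (H1)} and {\bf (H2)}, for each $x\in\R^{\Z^d}$ the system \eqref{SDE} has exactly one martingale solution $\PP_x$. The family $(\PP_x)$ is strong Markov, and $x\mapsto\PP_x$ is weakly continuous.
\end{theorem}

\begin{remark}
The dimension $d$ and the ellipticity constant $c_0$ are arbitrary. We assume neither translation invariance nor reversibility, and uniqueness holds among all solutions, with no density estimate imposed. We treat only time-independent coefficients and real-valued spins, and we make no claim about pathwise uniqueness.
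\end{remark}

The proof rests on a finite volume estimate. For a finite set $V\subset\Z^d$, an {\it $\eps$-operator} on $V$ is an operator
$$
\sL=\sum_{i\in V}(a_i\p_i^2+b_i\p_i),\qquad |a_i-1|\le\eps,\quad |b_i|\le\eps,
$$
where $a_i,b_i\in C_b^\infty(\R^V)$ depend only on $(x_j)_{j\sim i}$. Let $\sY$ be the class of all processes in $\R^V$ with a deterministic starting point and
$$
\dif Y^i_t=\beta^i_t\dif t+\sqrt{2\alpha^i_t}\,\dif W^i_t,\qquad \tfrac12\le\alpha^i\le2,\quad|\beta^i|\le1,
$$
where $\alpha,\beta$ are arbitrary progressively measurable processes.

\begin{theorem}\label{Main2}
There are $\eps_0,C>0$, depending only on $d$ and $r_0$, with the following property. Let $V$ be a box with at most $L\ge4$ sites on each side, and let $\sL$ be an $\eps_0$-operator on $V$. Let $f\in C_b^\infty$ depend only on the coordinates in $\Gamma\subset V$, with $|f|\le1$, and put $u=(1-\sL)^{-1}f$. Then for all $Y\in\sY$ and $k\in V$,
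$$
\Big(\E\int_0^\infty e^{-t}\big(|\p_ku|+|\p_k^2u|\big)^7(Y_t)\dif t\Big)^{1/7}\le\exp\Big((\log L)^C-\frac{\dist(k,\Gamma)}{\sqrt L}\Big).
$$
\end{theorem}

Note that $\eps_0$ does not depend on the volume and that $Y$ need not be related to $\sL$. This is what controls the unknown influence of the rest of the lattice on a box.

We first prove a dimension-free $W^{2,6}$-estimate with respect to the Green measure of $\sL$ itself, by freezing only the coefficients that see one given coordinate. This part adapts the sharp function method (cf. \cite{Kr07}, and \cite{JM} for semigroups) and the obstacle decomposition of Ouyang, Spector and Stockdale \cite{OSS}. The ensuing pointwise bounds are in the spirit of partial Schauder estimates \cite{DK}. We then pass from the Green measure to an arbitrary $Y$ at a quasi-polynomial cost in $L$, using Carleson type stopping times as in \cite{FKP} and a sparse decomposition as in \cite{Le}. An induction from $\sqrt L$ to $L$, modelled on multiscale analysis \cite{FS}, absorbs this cost.

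\medskip

Section 2 contains estimates for the class $\sY$. Sections 3, 4 and 5 give the dimension-free estimate, its pointwise consequences and the change of measure. Theorems \ref{Main2} and \ref{Main1} are proved in Sections 6 and 7. Our conventions are these:
\begin{itemize}
\item $|\cdot|$ is the maximum norm on $\Z^d$ and on $\R^V$, and $D_0:=(2r_0+1)^d$.
\item Unless stated otherwise, $C$ depends only on $d$ and $r_0$.
\item $\Lambda$ denotes a quantity of the form $\exp((\log L)^C)$. Both $C$ and $\Lambda$ may change from line to line.
\end{itemize}

\section{Preliminaries}

Let $m:=|V|$. By adding coordinates on which nothing depends, we may assume $m\ge3$. Let $\sC$ be the space of smooth functions on $\R^V$ all of whose derivatives grow at most polynomially. Let $\sA_i^0$ and $\sA_i^1$ be the subspaces of functions that are, respectively, constant and affine in $x_i$. For an $\eps$-operator $\sL$ with $\eps\le1/2$ and an integer $n\ge0$, put
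$$
\lambda_n:=4^n,\quad R_n:=(\lambda_n-\sL)^{-1},\quad P_n:=\lambda_nR_n,\quad S_n:=(\lambda_n-1)R_n.
$$
These operators preserve $\sC$. The kernel $P_n(x,\cdot)$ is the law of the diffusion at an independent exponential time of rate $\lambda_n$, so $P_{n+1}\le4P_n$. We write
$$
\|f\|_{q;n,x}:=(P_n|f|^q(x))^{1/q},\qquad \nor f\nor_{q;n,x}:=(\widehat P_n|f|^q(x))^{1/q},
$$
where $\widehat P_nf(x)$ is the supremum of $\E\int_0^\infty\lambda_ne^{-\lambda_nt}f(Y_t)\dif t$ over $Y\in\sY$ with $Y_0=x$. The {\it Green measure} of $Y$ is $\mu^Y(f):=\E\int_0^\infty e^{-t}f(Y_t)\dif t$. The parabolic dilation by $2^n$ preserves the $\eps$-operators and $\sY$, and it turns scale $n$ into scale $0$. We use this freely.

To {\it switch off} a site $k$ means to replace $(a_k,b_k)$ by $(1,0)$. For $I\subset V$, let $\sL^I$ be obtained by switching off every $k$ with $k\sim i$ for some $i\in I$, and let $R_n^I,P_n^I$ be its resolvents. Under $\sL^I$ the coordinates in $I$ are Brownian motions, independent of each other and of the remaining coordinates.

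Let $\zeta_0,\zeta_1,\dots$ be independent of each other and of $Y$, where $\zeta_n=0$ with probability $1/4$ and otherwise $\zeta_n$ is exponential of rate $\lambda_n$. Laplace transforms show that $\sum_{k\ge n}\zeta_k$ is exponential of rate $\lambda_n$. Put $t_n:=\sum_{k<n}\zeta_k$ and $Z_n:=Y_{t_n}$ for $0\le n\le\infty$. Let $\cG_n$ be generated by $\zeta_0,\dots,\zeta_{n-1}$ and the past up to $t_n$. If $Y_0=x$, then
\begin{equation}\label{chain}
Z_\infty\sim\mu^Y,\qquad Z_n\sim\lambda_n^{-1}\delta_x+(1-\lambda_n^{-1})\mu^Y .
\end{equation}
If $Y$ is the diffusion of $\sL$, then $\E[f(Z_\infty)|\cG_n]=P_nf(Z_n)$. Finally, set
$$
\varpi_{n,z}(x):=\exp(2^n|x-z|/100).
$$

\begin{lemma}\label{L21}
\begin{enumerate}[(i)]
\item For $n'\ge n$, $\nor\varpi_{n,x}\nor_{25;n',x}\le(4m)^{2^{n-n'}}$. Moreover, the set $\{|\cdot-x|\ge2^{-n}t\}$ has $\widehat P_n(x,\cdot)$-mass at most $4me^{-t/4}$.
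\item (Krylov's estimate) For $q\ge1$,
$$
\nor f\nor_{q;0,z}\le e^{Cm^2/q}\sup_y e^{-|y-z|/(5q)}\|f\|_{L^{2mq}(y+[0,1]^V)} .
$$
\item If $Y\in\sY$ has no drift, $|y-Y_0|\le1$ and $r\le1$, then $\mu^Y\{|\cdot-y|\le r\}\ge(r/2m)^{Cm}$.
\item Let $\cE$ be closed, $f,g\ge0$ and $n\ge0$. Suppose that
$$
\E\int_0^\infty e^{-\lambda_nt}f(Y_t)\dif t\le\E\int_0^\infty e^{-\lambda_nt}g(Y_t)\dif t
$$
for all $Y\in\sY$ starting in $\cE$. Then $\mu^Y(f1_\cE)\le\mu^Y(g)$ for all $Y\in\sY$. The same holds with $\sY$ replaced by the diffusions of one operator.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Use the supermartingales $\exp(\pm(Y^i_t-x_i)/4-3t/8)$ and Jensen's inequality.

(ii) We follow the Monge--Amp\`ere argument of \cite{Kr80}. Let $g\in C_c^\infty$, $g\ge0$, $\|g\|_m=1$. Let $\nabla\phi$ be the Brenier map from $g^m\dif x$ to the uniform measure on $[0,1]^V$ (see \cite{Vi}). Then $\phi$ can be taken convex on $\R^V$ with $|\p_i\phi|\le1$, and $\Delta\phi\ge mg$ by the Jacobian equation. If $Y$ has no drift, It\^o's formula for mollifications of $\phi$ gives $\E\int_0^1g(Y_t)\dif t\le4$. Girsanov's theorem and the Cauchy--Schwarz inequality then give $\widehat P_0|g|\le e^{Cm}\|g\|_{2m}$ for all Borel $g$. Apply this to $|f|^q1_Q$ from the hitting time $\tau_Q$ of each unit cube $Q$ of the integer grid, and sum, using $\E e^{-\tau_Q}\le e^{-\dist(z,Q)/4}$.

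(iii) Let $\varrho^2:=r^2+\sum_i(x_i-y_i)^2$ and $\phi:=\varrho^{-16m}-(4m)^{-8m}$. Direct computation gives $\phi-\sum\alpha^i\p_i^2\phi\le Cm^2r^{-16m-2}1_{\{\varrho^2\le2r^2\}}$. Also $\phi(Y_0)\ge\frac12(2m)^{-8m}$. Now apply It\^o's formula.

(iv) We have $\mu^Y(f)=\E\int_0^\infty\lambda_ne^{-\lambda_nt}f(Y_{t_n+t})\dif t$. Condition at the first visit to $\cE$ after $t_n$.
\end{proof}

\begin{lemma}\label{L22}
Let $R^c_n$ be the resolvent of $\sum c_i\p_i^2$, with constants $c_i\in[\frac12,2]$. If $\phi$ is bounded and Lipschitz and $|\phi|\le1+|\cdot-z|$, then $\nor\p_k^2R_0^c\phi\nor_{m^2;0,z}\le m^C$.
\end{lemma}
\begin{proof}
The Riesz transforms have norm at most $Cp$ on $L^p$, $p\ge2$, in every dimension \cite{IM}. Hence $\p_k^2R_0^c$ has norm at most $Cp^2$. Take $p=2m^3$, and split $\phi$ according to whether $|\cdot-y|\le2$. On $y+[0,1]^V$ the first part has $L^p$-norm at most $Cp^24^{m/p}(1+|y-z|)$. By Gaussian integration by parts, the second is bounded there by $m^C(1+|y-z|)$. Apply Lemma \ref{L21}(ii).
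\end{proof}

We also use two standard facts. The first is Marchaud's inequality: if $|\phi(x+y)+\phi(x-y)-2\phi(x)|\le M|y|^{5/3}$ for $|y|\le1$, then
\begin{equation}\label{Mar}
\|\phi'\|_\infty\le C(Mr^{2/3}+r^{-1}\|\phi\|_\infty),\qquad 0<r\le1.
\end{equation}
It also holds locally. The second is Khasminskii's lemma: let $\tau_0\le\tau_1\le\cdots$ be stopping times with $\E[\#\{i>j:\tau_i<\infty\}|\cF_{\tau_j}]\le M$ for all $j$, where $M\ge1$. Then $\#\{i:\tau_i<\infty\}$ has $L^p$-norm at most $CpM$ for all $p\ge1$.

\section{Dimension-free estimates for the Green measure}

\begin{theorem}\label{T31}
There is $\eps_1(d,r_0)>0$ with the following property. Let $\eps\le\eps_1$, and let $\sL,\widetilde\sL$ be $\eps$-operators on a finite set whose coefficients differ at no more than $2D_0$ sites. Let the norms be those of $\sL$. Then for all $f\in\sC$, $n\ge0$, $x$ and $k$:
\begin{enumerate}[(a)]
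\item $|\widetilde P_nf-P_nf|(x)\le C\eps\|f\|_{5/4;n,x}$, and $\widetilde P_n|f|(x)\le2\|f\|_{5/4;n,x}$;
\item $\|\p_k^2\widetilde R_nf\|_{6;n,x}+2^n\|\p_k\widetilde R_nf\|_{6;n,x}\le C\max_ie^{-2|i-k|}\inf_{g\in\sA^0_i}\|f-g\|_{6;n,x}$;
\item if $\widetilde\sL$ has no drift, $\|\p_k^2\widetilde R_nf\|_{6;n,x}\le C\max_ie^{-2|i-k|}\inf_{g\in\sA^1_i}\|f-g\|_{6;n,x}$.
\end{enumerate}
\end{theorem}

\subsection{Two lemmas}

\begin{lemma}\label{L32}
If $\sL=\sL^{\{i\}}$, then $\|\p_i^2R_nf\|_{2;n,x}+2^n\|\p_iR_nf\|_{2;n,x}\le C\|f\|_{2;n,x}$.
\end{lemma}
\begin{proof}
Let $n=0$ and $x=0$. Write the diffusion as $(B,\xi)$, where $B$ is the $i$-th coordinate, with semigroup $p_t$. By the Markov property and Jensen's inequality, we may fix the path of $\xi$. It then suffices to bound the operators
$$
f\mapsto\int_r^\infty e^{r-t}\p^lp_{t-r}f(t,\cdot)\dif t,\qquad l=1,2,
$$
on $L^2(e^{-t}\dif t\otimes{\rm Law}(B_t))$. The operator $\p p_{t-r}$ has norm at most $(t-r)^{-1/2}$ from $L^2({\rm Law}(B_t))$ to $L^2({\rm Law}(B_r))$, so Young's inequality handles $l=1$. The operator $\p^2p_{t-r}$ maps the $k$-th normalized Hermite polynomial for $B_t$ to $\frac{\sqrt{k(k-1)}}{2r}(r/t)^{k/2}$ times the $(k-2)$-th one for $B_r$. By Hardy's inequality, this kernel on $\{r<t\}$ has norm $\sqrt{k/(k-1)}$ on $L^2(\dif t)$ for $k\ge2$.
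\end{proof}

\begin{lemma}\label{L33}
Let $h\in\sC$, and let $G\ge0$ be continuous with polynomial growth. If $P_n|h-S_nh|\le(P_nG^4)^{1/4}$ everywhere for all $n\ge0$, then $\|h\|_{6;0,x}\le C\|G\|_{6;0,x}$.
\end{lemma}
\begin{proof}
Let $\mu=P_0(x,\cdot)$, and let $\|\cdot\|$ be the norm of $L^6(\mu)$. The semigroup $e^{t(\sL-1)}$ is positive and contractive on every $L^q(\mu)$, and the $S_n$ are its Abel means. Put $d_k:=(S_{k+1}-S_k)h$. We proceed in three steps.

\medskip\noindent
(i) The resolvent identity gives $d_k=\frac34P_{k+1}(h-S_kh)$, so $|d_k|\le3(P_kG^4)^{1/4}$. By the Hopf--Dunford--Schwartz maximal inequality \cite{DS}, $\|\sup_k|d_k|\|\le C\|G\|$. The symbols of the operators $\sum\pm(S_{k+1}-S_k)$ satisfy Mikhlin's condition on the imaginary axis, uniformly in the signs. Coifman--Weiss transference \cite{CW} and Khintchine's inequality therefore give $\|(\sum d_k^2)^{1/2}\|\le C\|h\|$.

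Let $\gamma_0:=\sup_n(P_nG^4(Z_n))^{1/4}$. By Doob's inequality, $\E\gamma_0^6\le C\|G\|^6$. The disjoint events $\{t_k=0<t_{k+1}\}$ have probabilities $\frac34\lambda_k^{-1}$, so $\sum\lambda_k^{-1}d_k(x)^6\le C\E\gamma_0^6$. Hence $e_k:=\|d_k\|+\lambda_k^{-1/6}|d_k(x)|$ satisfies
\begin{equation}\label{ek}
\sum_ke_k^6\le C\|G\|^4\|h\|^2+C\|G\|^6.
\end{equation}

\noindent
(ii) Let $k<n$. From $(b-a)^6\le C(b^6-a^6-6a^5(b-a))$ and \eqref{chain} we get
$$
\E|d_k(Z_\infty)-d_k(Z_n)|^6\le C\mu\big(d_k^5(1-S_n)d_k\big)+C\lambda_n^{-1}\big(d_k^6+|d_k|^5|P_nd_k|\big)(x).
$$
Here $|P_nd_k(x)|\le\lambda_n^{1/6}\|d_k\|$, and the resolvent identity gives
$$
(1-S_n)d_k=\frac{3\lambda_k}{\lambda_n-\lambda_k}(1-S_{k+1})\sum_{k\le j<n}d_j .
$$
So $d_k(Z_\infty)-d_k(Z_n)$ has $L^6$-norm at most $C2^{(k-n)/4}\sum_{k\le j<n}e_j$. Since $S_nh=\sum_{k<n}d_k$, Young's inequality yields
\begin{equation}\label{ek2}
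\sum_n\E|S_nh(Z_\infty)-S_nh(Z_n)|^6\le C\sum_ke_k^6.
\end{equation}

\noindent
(iii) Put $c_{-1}:=0$, $c_n:=S_nh(Z_n)$ and
$$
\gamma:=\gamma_0+\sup_k|d_k(Z_\infty)|+\sup_n|S_nh(Z_\infty)-c_n|.
$$
By hypothesis, $\E[|h(Z_\infty)-c_{n-1}|\,|\cG_n]\le\E[\gamma|\cG_n]$ for all $n\ge0$. Garsia's martingale form of the Fefferman--Stein inequality \cite[Chapter III]{Ga} states that this implies $\E h(Z_\infty)^6\le C\E\gamma^6$. Since $\|h\|<\infty$, the lemma follows from \eqref{ek} and \eqref{ek2}.
\end{proof}

\subsection{Proof of Theorem \ref{T31}}
Let $\kappa(\sL)$ be the least constant such that, for all $f,k,n,x$,
$$
\|\p_k^2R_nf\|_{5/4;n,x}+2^n\|\p_kR_nf\|_{5/4;n,x}\le\kappa(\sL)\|f\|_{5/4;n,x}.
$$
The proof has five steps.

\medskip\noindent
(i) Let $\sL'$ be any other $\eps$-operator, and suppose that
$$
\eta:=\kappa(\sL)\sum_k(\|a_k-a_k'\|_\infty+\|b_k-b_k'\|_\infty)\le\tfrac12.
$$
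Write $R_n'f=R_nF$, where $F=f+(\sL'-\sL)R_nF$. Then $\|F-f\|_{5/4;n,x}\le\eta\|F\|_{5/4;n,x}$, so
\begin{equation}\label{pert}
|P_n'f-P_nf|(x)\le2\eta\|f\|_{5/4;n,x}.
\end{equation}

\noindent
(ii) The constant $\kappa(\sL)$ is bounded in terms of $m$ and finitely many derivatives of the coefficients. Indeed, rescaling to $n=0$ does not increase these derivatives. The density of $P_0(x,\cdot)$ is comparable to the $A_1$-weight $|\cdot-x|^{2-m}$ near $x$. Away from $x$ it solves the adjoint equation, so it satisfies Harnack's inequality on unit balls. It remains to sum the weighted interior Calder\'on--Zygmund estimates over unit balls and to use $\|R_0f\|_{5/4;0,x}\le5\|f\|_{5/4;0,x}$.

\medskip\noindent
(iii) Assume that for every $i$, with $\sL':=\widetilde\sL^{\{i\}}$, we have everywhere
\begin{equation}\label{comp}
|P'_nf-P_nf|\le\eta\min\big((P_nf^2)^{1/2},(P_n'f^2)^{1/2}\big),\qquad n\ge0,\ f\in\sC.
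\end{equation}
We claim that (b) and (c) hold if $\eta$ and $\eps$ are small, depending only on $d$ and $r_0$. Let $u=\widetilde R_0f$ and $h=\p_i^lu$, where $l\in\{1,2\}$ in case (b) and $l=2$ in case (c). Take $g\in\sA_i^0$ or $g\in\sA^1_i$, respectively, and put $F:=f-g+(\widetilde\sL-\sL')u$. Then $u=R_n'(F+g)+S_n'u$. Since $\p_i$ commutes with $\sL'$,
$$
h-S_nh=\p_i^lR_n'F+(S_n'-S_n)h.
$$
By \eqref{comp}, Lemma \ref{L32} and \eqref{comp} again, $P_n|\p_i^lR_n'F|\le C(P_nF^4)^{1/4}$. Also
$$
P_n|(S'_n-S_n)h|\le\eta(P_nP_nh^2)^{1/2}\le2\eta(P_nh^4)^{1/4}.
$$
So Lemma \ref{L33} gives $\|h\|_{6;0,x}\le C\|F\|_{6;0,x}+C\eta\|h\|_{6;0,x}$. Let $H_i$ be the left side of (b) or (c) at the site $i$, with $n=0$. For small $\eta$ we obtain
$$
H_i\le C\inf_g\|f-g\|_{6;0,x}+C\eps\max_{k\sim i}H_k.
$$
Multiply by $e^{-2|i-k_0|}$ and take the maximum over $i$. This proves the claim at the site $k_0$, provided $C\eps e^{2r_0}\le1/2$.

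\medskip\noindent
(iv) If (b) holds with $\widetilde\sL=\sL$, then $\kappa(\sL)\le C_1(d,r_0)$. To see this, let $T=\p_k^lR_0$ and $\mu=P_0(x,\cdot)$. By approximation, the $L^6(\mu)$-bound for $T$ extends to bounded Borel functions. Let $f\ge0$ be bounded and $t>0$. Let $\phi\in L^\infty\cap\bigcap_{p<\infty}W^{2,p}_{loc}$ solve the obstacle problem $\min\{(1-\sL)\phi-f+t,\phi\}=0$ (see \cite{Fr}), and put $g:=f-(1-\sL)\phi$.

Then $g=t$ on $\{\phi>0\}$. Almost everywhere on $\{\phi=0\}$ we have $g=f\le t$ and $Tf=Tg$. Moreover, $\mu(g)=\mu(f)-\phi(x)\le\mu(f)$. Hence
$$
\mu(|Tf|>t)\le\mu(\phi>0)+Ct^{-6}\mu(g^6)\le C\mu(f)/t,
$$
and Marcinkiewicz interpolation gives the assertion.

\medskip\noindent
(v) For $\theta\in[0,1]$, let $\mathscr F_\theta$ be the family obtained from $(1-\theta)\Delta+\theta\sL$ by switching off arbitrary sets of sites. Consider the statement that $\kappa\le C_1$ on $\mathscr F_\theta$. It holds for $\theta=0$ by (iii) and (iv).

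Suppose it holds for $\theta$. Let $\mathscr M'\in\mathscr F_{\theta'}$, and let $\mathscr M$ be the corresponding member of $\mathscr F_\theta$. In the sequence $\mathscr M',\mathscr M,\mathscr M^{\{i\}},(\mathscr M')^{\{i\}}$, each adjacent pair satisfies \eqref{pert} in both directions with $\eta=C\eps$. For the middle pair this follows from $\kappa\le C_1$. For the outer pairs it follows from (ii), if $|\theta'-\theta|$ is below a positive number that does not depend on $\theta$. Since $(5/4)^3<2$, composing the three estimates gives \eqref{comp} for $\mathscr M'$, with $\eta=C\eps$. By (iii) and (iv), $\kappa(\mathscr M')\le C_1$.

After finitely many steps we reach $\theta=1$. Thus $\kappa\le C_1$ for every $\eps$-operator. Now \eqref{pert} gives (a) and \eqref{comp}, and (iii) gives (b) and (c).\qed

\begin{corollary}\label{C34}
Let $\eps\le\eps_1$, and let $f\in C_b^\infty$ with $|f|\le2$ depend only on the coordinates in $\Gamma$. Then $|\p_jP_nf|\le C2^n$. If $\sL'$ is obtained by switching off the sites in a set $I$, then
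$$
|P_nf-P_n'f|\le C\sum_{l\in I}e^{-2\dist(l,\Gamma)}.
$$
\end{corollary}
\begin{proof}
Let $n=0$. We have $P_0f=P_0^{\{j\}}F$ with $\|F\|_{6;0,x}\le C$, by (b). Gaussian integration by parts and H\"older's inequality give $|\p_jP_0^{\{j\}}F|\le C(P_0^{\{j\}}|F|^3)^{1/3}$, which is bounded by (a). For the second claim, switch off one site at a time and apply (a) and (b) to $P_0f-P_0'f=P_0'(\sL-\sL')R_0f$.
\end{proof}

\section{Pointwise estimates}

From now until the end of Subsection 6.2, $\sL$ is an $\eps$-operator {\it without drift} on a box $V$ with at most $L$ sites on each side, and $\eps$ is small. We fix positive weights with
$$
w_j\le e^{|j-k|/\sqrt L}w_k,\qquad j,k\in V,
$$
and an even integer $s$ with $L^{A}\le2^s<4L^A$. Here $A=A(d,r_0)$ is large enough for the finitely many requirements below. The factors written $L^C$ do not depend on $A$, while $\Lambda$ may. Statements involving $s$ are made for $L\ge L_1(d,r_0)$.

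Let $\delta_{j,y}u:=u(\cdot+ye_j)-u$ and $\delta^2_{k,y}u:=\delta_{k,y}u+\delta_{k,-y}u$. For $j\neq k$ define
\begin{gather*}
|u|_{k,n}:=4^n\sup_{|y|\le2^{-n}}|\delta^2_{k,y}u|,\qquad |u|_{jk,n}:=4^n\sup_{|y|,|y'|\le2^{-n}}|\delta_{j,y'}\delta^2_{k,y}u|,\\
\langle f\rangle_{k,n}(x):=\inf_{g\in\sA_k^1}\ \sup_{|x'-x|\le2^{-n}}\|f-g\|_{6;n,x'}.
\end{gather*}
Define $\langle f\rangle_{jk,n}$ in the same way, with $\sA_k^1+\sA_j^0$ in place of $\sA_k^1$. The corresponding localized seminorms are
\begin{gather*}
N_n(u;z):=\sup_{x,k}\frac{|u|_{k,n}(x)}{w_k\varpi_{n,z}(x)},\qquad
N^+_n(u;z):=\sup_{x,k,\,t\ge0}\frac{2^{-t}|u|_{k,n+t}(x)}{w_k\varpi_{n,z}(x)},\\
\Omega_n(f;z):=\sup_{x,k}\frac{\langle f\rangle_{k,n}(x)}{w_k\varpi_{n,z}(x)}.
\end{gather*}
Each changes by at most the factor $\varpi_{n,z}(z')$ when $z$ is replaced by $z'$. Put $N_n^*:=\sup_{n'\ge n}N_{n'}$ and $\Omega_n^*:=\sup_{n'\ge n}\Omega_{n'}$. Note that $|\p_k^2u|\le w_kN_n^*(u)$.

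Given $x$ and $n$, let $E_j$ set the $j$-th variable equal to $x_j$. Let $\Pi_k$ be affine interpolation in the $k$-th variable at the nodes $x_k$ and $x_k+2^{-n}$. Then $|(1-\Pi_k)u(y)|$ is at most $C(1+2^n|y_k-x_k|)^24^{-n}$ times the supremum of $|u|_{k,n}$ along the relevant segment. Together with Lemma \ref{L21}(i) and $P_{n+1}\le4P_n$, this gives
\begin{equation}\label{easy}
\Omega_n(\lambda_nu)\le L^CN_n(u),\quad \Omega_{n+t}\le2^{t/3}\Omega_n,\quad N_{n+t}\le N^+_{n+t}\le2^tN_n^+.
\end{equation}

\begin{lemma}\label{L41}
For $F,f\in\sC$ and $n,t\ge0$,
\begin{gather}
|R_0^{\{k\}}F|_{k,n}\le C\sum_{n'\le n}\langle F\rangle_{k,n'},\qquad
|R_0^{\{j,k\}}F|_{jk,n}\le C\sum_{n'\le n}2^{(n'-n)/2}\langle F\rangle_{jk,n'},\label{basic}\\
|R_nf|_{k,n+t}\le C2^{t/3}w_k\varpi_{n,z}\,\Omega_n(f;z).\label{grow}
\end{gather}
Moreover, if $u=R_{n_0}f$ and $n\ge n_0$, then
\begin{equation}\label{grow2}
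N_n^+(u)\le L^C\big(N_n(u)+\Omega_n(f)\big).
\end{equation}
\end{lemma}
\begin{proof}
Write $R_0^I=R_n^I+\sum_{n'<n}(R^I_{n'}-R^I_{n'+1})$. In each term we may subtract from $F$ any admissible $g$, since the differences annihilate its image. For the first term, bound the differences by the values. The other terms are integrals of $e^{t\sL^I}$ against a weight at most $3\lambda_{n'}te^{-\lambda_{n'}t}$.

Consider a difference of order $l$ and step at most $r=2^{-n}$ in the Brownian coordinates. Applied to $e^{t\sL^I}F$, it is at most $C\min(1,r^lt^{-l/2})$ times an average of $(e^{t\sL^I}F^2)^{1/2}$ over points within distance $r$. The Cauchy--Schwarz inequality in $t$ and Theorem \ref{T31}(a) now give \eqref{basic}.

For \eqref{grow}, let $n=0$ and $u=R_0f=R_0^{\{k\}}F$, where $F=f+\sum_{l\sim k}(a_l-1)\p_l^2u$. By Theorem \ref{T31}(c),
$$
\langle F\rangle_{k,n'}\le2^{n'/3}\langle F\rangle_{k,0}\le C2^{n'/3}\max_ie^{-2|i-k|}\langle f\rangle_{i,0},
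$$
and we apply \eqref{basic}. Finally, \eqref{grow2} follows from \eqref{grow}, \eqref{easy} and $u=R_n[f+(\lambda_n-\lambda_{n_0})u]$.
\end{proof}

The next lemma says that at small scales the second differences at a site hardly depend on distant coordinates.

\begin{lemma}\label{L42}
Let $v=P_0U$ with $N_0^+(U;z)\le1$, and write $\varpi=\varpi_{0,z}$. Then
\begin{equation}\label{two}
|v|_{k,n}\le L^C2^{n/3}w_k\varpi,\qquad |v|_{jk,n}\le L^C\big(2^{-n/4}+2^ne^{-|j-k|/2}\big)w_k\varpi.
\end{equation}
Consequently, if $s\le n\le4s$, $|y|\le2^{-n}$, and $x_j=x_j'$ whenever $|j-k|\le20s$, then
\begin{equation}\label{loc}
4^n|\delta^2_{k,y}v(x)-\delta^2_{k,y}v(x')|\le L^C2^{-s/4}(1+2^n|x-x'|)\,w_k\max(\varpi(x),\varpi(x')).
\end{equation}
\end{lemma}
\begin{proof}
The first bound is \eqref{grow}. Put $\psi_{jk}:=(2^{-n/4}+2^ne^{-|j-k|/2})w_k\varpi(x)$, and let $\sT$ be the supremum of $|v|_{jk,n}(x)/\psi_{jk}$ over $j\ne k$, $n$ and $x$. It is finite because $v\in\sC$.

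Fix $n$ and $x$, and write $\|\cdot\|:=\sup_{|x'-x|\le2^{-n}}\|\cdot\|_{6;n,x'}$. We have $v=R_nf$ with $f=U+(\lambda_n-1)v$. By the first bound and Theorem \ref{T31}(c),
\begin{equation}\label{triv}
\|(1-\Pi_k)f\|+\|\p_k^2v\|\le L^C2^{n/3}w_k\varpi(x).
\end{equation}
For $j\ne k$ we also have
\begin{equation}\label{triv2}
\|(1-E_j)(1-\Pi_k)f\|\le(C\sT+L^C)\psi_{jk}.
\end{equation}
If $2^n\ge m$, this follows from the definition of $\sT$, because the moments of $\varpi_{0,x}$ in Lemma \ref{L21}(i) are then bounded by an absolute constant. If $2^n<m$, it follows from the first bound in \eqref{two}.

With distances taken in $\|\cdot\|$, let
$$
\sM_{jk}:=\dist(\p_k^2v,\sA_j^0)+\dist(\p_j^2v,\sA_k^1),\qquad \sM:=\max_{j,k}\sM_{jk}/\psi_{jk}.
$$
For $|j-k|\le4r_0$, \eqref{triv} gives $\sM_{jk}\le L^C\psi_{jk}$. In general, $R_n^{\{j\}}E_jf\in\sA_j^0$ and $R_n^{\{k\}}\Pi_kf\in\sA^1_k$, and
\begin{align*}
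v-R_n^{\{j\}}E_jf&=R_n^{\{j\}}g_1,&g_1&:=(1-E_j)f+\textstyle\sum_{l\sim j}(a_l-1)\p_l^2v,\\
v-R_n^{\{k\}}\Pi_kf&=R_n^{\{k\}}g_2,&g_2&:=(1-\Pi_k)f+\textstyle\sum_{l\sim k}(a_l-1)\p_l^2v.
\end{align*}
If $|i-j|>2r_0$, the coefficients in $g_1$ do not depend on $x_i$. Otherwise we use \eqref{triv}. In this way \eqref{triv2} gives, for all $i$,
$$
\dist(g_1,\sA_i^1)\le(C\sT+L^C+C\eps\sM)\psi_{ji},\qquad\dist(g_2,\sA_i^0)\le(C\sT+L^C+C\eps\sM)\psi_{ik}.
$$
Since $\psi_{j'k'}\le e^{|j-j'|+|k-k'|}\psi_{jk}$, Theorem \ref{T31}(c) yields $\sM\le C\sT+L^C+C\eps\sM$. Hence $\sM\le C\sT+L^C$.

Now let $|j-k|>4r_0$. Then $v=R_0^{\{j,k\}}F$, where $F=U+\sum(a_l-1)\p_l^2v$ and the sum runs over $l\sim j$ and $l\sim k$. Therefore
$$
\langle F\rangle_{jk,n}(x)\le\langle U\rangle_{k,n}(x)+\eps\sum_{l\sim k}\sM_{jl}+\eps\sum_{l\sim j}\sM_{lk}\le(L^C+C\eps\sT)\psi_{jk}.
$$
This holds for every $n$ and $x$. By \eqref{basic}, $\sT\le L^C+C\eps\sT$, the pairs with $|j-k|\le4r_0$ being covered by the first bound. This proves \eqref{two}. To obtain \eqref{loc}, change one coordinate at a time.
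\end{proof}

\begin{lemma}\label{L43}
In the setting of Lemma \ref{L42}, for each $z'$ we can write $v=v_0+\sum_{j\in V}U_j$, where $U_j$ depends only on the $x_i$ with $|i-j|\le40s$, and
$$
N_s^+(U_j;z')\le L^C2^s\varpi(z'),\qquad N_s^+(v_0;z')\le L^C2^{-s/4}\varpi(z').
$$
\end{lemma}
\begin{proof}
Order $V$, and let $E_I$ set the coordinates in $I$ equal to those of $z'$. Put
$$
V_j:=E_{\{i<j\}}(1-E_j)v,\qquad U_j:=E_{\{i:|i-j|>40s\}}V_j.
$$
The first estimate follows from \eqref{two}, and $v_0=v(z')+\sum_j(V_j-U_j)$. Let $\phi=\delta^2_{k,y}v$. Then $\delta^2_{k,y}V_j$ equals $0$, $E_{\{i<k\}}\phi$ or $E_{\{i<j\}}(1-E_j)\phi$, according as $j>k$, $j=k$ or $j<k$.

If $|j-k|\le20s$, then passing from $V_j$ to $U_j$ changes only coordinates at distance more than $20s$ from $k$. If $|j-k|>20s$, each of $\delta^2_{k,y}V_j$ and $\delta^2_{k,y}U_j$ is zero or is a difference of $\phi$ in $x_j$. In both cases \eqref{loc} gives the required bound at the scales $s\le n\le4s$. For $n>4s$, use the first bound in \eqref{two} and $2^{s-n}2^{n/3}\le2^{-s}$.
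\end{proof}

\begin{lemma}\label{L44}
For $f\in\sC$, $n\ge0$ and $t\ge1$, the set
$$
\Big\{z:\ N_{n'}(R_nf;z)>t\max_{n\le n''\le n'}\Omega_{n''}(f;z)\ \text{ for some }n'\ge n\Big\}
$$
has $P_n(z_0,\cdot)$-measure at most $\Lambda t^{-1/2}$, for every $z_0$.
\end{lemma}
\begin{proof}
By scaling, take the initial scale to be $0$. Put $u=R_0f$ and $\cH:=\sum_kw_k^{-1}\sup_{n\ge0}|u|_{k,n}$.

\medskip\noindent
(i) We show that $P_0\cH(z_0)\le L^C\Omega_0(f;z_0)$. Let $\chi(y)=e^{-|y|/10}$ and
$$
\mu':=\int\chi(y)P_0^{\{k\}}(z_0+ye_k,\cdot)\dif y.
$$
Given the time and the other coordinates, the $k$-th coordinate under $\mu'$ has a density whose logarithm is $\frac1{10}$-Lipschitz. So the one-dimensional maximal operator in $x_k$, over radii at most $1$, is bounded on $L^4(\mu')$. This operator, applied to $\p_k^2u$, dominates $\sup_n|u|_{k,n}$.

The Cauchy--Schwarz inequality gives $P_0^{\{k\}}\phi(z_0)\le C\|\phi\|_{L^2(\mu')}$, so $P_0\phi(z_0)\le C\|\phi\|_{L^4(\mu')}$ by Theorem \ref{T31}(a). Finally, $\|\p_k^2u\|_{L^4(\mu')}\le Cw_k\Omega_0(f;z_0)$ by Theorem \ref{T31}(a) and (c).

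\medskip\noindent
(ii) We show that for $n\ge1$,
\begin{equation}\label{rec}
N_{n+s}(u)\le\tfrac12N_n(u)+\Lambda\big(\Omega_n(f)+P_n\cH\big).
\end{equation}
Write $u=R_nf+v$ with $v=S_nu$, and rescale so that $n$ becomes $0$. Fix $z$, and put $B:=N_0(u;z)+\Omega_0(f;z)$ and $\Theta:=N_s(v;z)$. By \eqref{grow}, the term $R_nf$ contributes at most $C2^s\Omega_0(f;z)$. So we may assume $\Theta\ge B/2>0$. By \eqref{grow2}, Lemma \ref{L42} applies to $v/(L^CB)$.

Choose $k$, $x$ and $|y|\le2^{-s}$ with $4^s|\delta^2_{k,y}v(x)|\ge\frac12\Theta w_k\varpi_{s,z}(x)$. Comparison with \eqref{two} shows that $|x-z|\le Cs2^{-s}$. Let
$$
\cE:=\{x':|x'-z|\le L^22^{-s},\ \ |x'_j-x_j|\le2^{-3s}\text{ for }|j-k|\le20s\}.
$$
By \eqref{two} and \eqref{Mar}, $|\p_j\delta^2_{k,y}v|\le L^CBw_k$ near $z$ for $|j-k|\le20s$. Together with \eqref{loc}, this gives $|v|_{k,s}\ge\Theta w_k/4$ on $\cE$, if $A$ is large. Hence $\Theta\le4\cH+C2^s\Omega_0(f;z)$ on $\cE$.

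Choose $s'$ with $L\le2^{s-s'}<2L$. Apply Lemma \ref{L21}(iii) at scale $s'$ to the at most $(41s)^d$ coordinates near $k$, and Lemma \ref{L21}(i) to the rest. We get
$$
P_0(z,\cE)\ge4^{-s'}\big(e^{-Cs^{d+1}}-4me^{-L/8}\big)\ge1/\Lambda,
$$
which proves \eqref{rec}.

\medskip\noindent
(iii) By \eqref{rec}, and by \eqref{grow} for $n\le s$,
$$
N_n(u)\le\Lambda\Big(\max_{n''\le n}\Omega_{n''}(f)+\sup_{n''\ge1}P_{n''}\cH\Big).
$$
Also $\Omega_0(f;z)\ge\Omega_0(f;z_0)/\varpi_{0,z_0}(z)$. By Lemma \ref{L21}(i), the set $\{\varpi_{0,z_0}>\sqrt t\}$ has measure at most $L^Ct^{-1/2}$. Outside this set, use (i) and the weak type $(1,1)$ inequality for the Abel means $S_{n''}$ \cite{DS}.
\end{proof}

\section{Change of measure}

We call $P_na_k$ the {\it effective coefficient} of the site $k$ at scale $n$. We first count its oscillations in small dimension. Let $q_n(z)$ be the dyadic cube of side $2^{-n}$ containing $z$.

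\begin{lemma}\label{L51}
Consider an $\eps$-operator without drift on $m'\le(3s)^d$ sites. Let $f\in C_b^\infty$, $|f|\le2$, and $f_n:=P_nf$. Given $n_0$ and $z$, put $\sigma_0:=n_0$. Let $\sigma_{i+1}$ be the least $n>\sigma_i$ for which
$$
\{f_{n'}(z'):\ \sigma_i\le n'\le n,\ \dist(z',q_{n'}(z))\le2^{2s-n'}\}
$$
has diameter greater than $2^{-s-1}$. Then $J_{n_0}(z):=\#\{i\ge1:\sigma_i<\infty\}$ has Lebesgue mean at most $\Lambda$ on every dyadic cube of side $2^{-n_0}$.
\end{lemma}
\begin{proof}
Let $n_0=0$, $\mu=P_0(x,\cdot)$, $M_n=f_n(Z_n)$ and $\gamma=2^{-s-3}$. Put
$$
o_n(z):=\sup\{|f_n(z')-f_n(z)|:|z'-z|\le2^{2s+1-n}\}.
$$
Take $z=Z_\infty$. On each finite interval $[\sigma_i,\sigma_{i+1}]$ with $i\ge1$, one of three things happens: $o_n(Z_\infty)\ge\gamma$ for some $n$; or $|f_n(Z_\infty)-M_{n-1}|\ge\gamma/2$ for some $n$; or the bounded martingale $M_{n-1}$ oscillates by more than $\gamma$.

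The third case occurs at most $C\gamma^{-2}$ times in expectation. So does the second, since \eqref{chain} gives $\E|f_n(Z_\infty)-M_{n-1}|^2\le\frac43\E|M_n-M_{n-1}|^2$.

For the first case, let $n_1:=n-2s-1\ge1$, and suppose $o_n(z)\ge\gamma$. By Corollary \ref{C34}, $|f_n-f_{n_1}(z)|\ge\gamma/4$ on a ball of radius $\gamma2^{-n}/(Cm')$ centered within $2^{-n_1}$ of $z$. So Lemma \ref{L21}(iii) gives $\E[|M_n-M_{n_1}|^2|Z_{n_1}=z]\ge1/\Lambda$. Since $\mu\le\frac43{\rm Law}(Z_{n_1})$, we get $\sum_n\mu(o_n\ge\gamma)\le\Lambda$.

Thus $P_nJ_n\le\Lambda$ everywhere, for every $n$. On a closed dyadic cube $q$ of side $2^{-n}$, Lemma \ref{L21}(iii) gives $P_n1_q\ge1/\Lambda$. By Lemma \ref{L21}(iv), $\mu(J_n1_q)\le\Lambda\mu(q)$. The $\sigma_i$ are stopping times of the dyadic filtration, so Khasminskii's lemma gives $\|J_0\|_{L^p(\mu)}\le p\Lambda$.

Now switch off the sites one at a time and use Theorem \ref{T31}(a). The integral of $J_0$ against the Green measure of $\Delta$ with pole $x$ is then at most $4\|J_0\|_{L^p(\mu)}$, where $p=2^{m'}\le\Lambda$. That measure has density at least $e^{-Cm'}$ on $q_0(x)$.
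\end{proof}

Let $K$ be a power of two with $L^{2d}\le K<2L^{2d}$.

\begin{proposition}\label{P52}
Let $\rho_j\ge0$, $j\ge0$, be $(10K)^{-1}$-Lipschitz functions on $\R^V$ with $\rho_0=1$ and $\rho_{j+1}\le\rho_j/8$. Assume that
\begin{equation}\label{tight}
P_n(z,\{\rho_{j+1}>0\})\le\tfrac1{10}\quad\text{whenever}\quad2^{-n}\le\rho_j(z)\le2^{2-n}.
\end{equation}
Then $\Sigma:=\#\{j:\rho_j>0\}$ satisfies $\nor\Sigma\nor_{p;0,z}\le p\Lambda$ for all $p\ge1$ and all $z$.
\end{proposition}
\begin{proof}
Call a dyadic cube of side $K2^{-n}$ a cube of level $n$. Equip a cube of level $0$ with normalized Lebesgue measure and the filtration $(\cF_n)$ of the levels. Let $\tau_j(z)$ be the first $n$ such that $\rho_j\ge2^{-n}$ on the cube of level $n$ containing $z$. Then $\tau_j<\infty$ exactly when $\rho_j>0$. In that case $\rho_j\le3\cdot2^{-\tau_j}$ on the cube, so $\tau_{j+1}>\tau_j$.

Suppose $\tau_{j+1}(z)<\infty$. We call $j$ {\it quiet} at $z$ if, for every $k$, the function $(n,z')\mapsto P_na_k(z')$ oscillates by at most $2^{-s}$ on
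$$
\{\tau_j(z)\le n\le\tau_{j+1}(z)+s,\ |z'-z|\le2^{2s-n}\}.
$$
Otherwise we call $j$ {\it active} at $z$. The proof has three steps.

\medskip\noindent
(i) Given $\cF_{\tau_j}$, the expected number of active $i\ge j$ is at most $\Lambda$. Indeed, switch off all sites at distance more than $s$ from $k$. By Corollary \ref{C34}, this changes $P_na_k$ by at most $L^Ce^{-2s}\le2^{-s-2}$, and the new function is of the kind considered in Lemma \ref{L51}. Take $n_0=\tau_j$ there. If $i$ is active because of $k$, then $(\tau_i,\tau_{i+1}+s]$ contains one of the corresponding times $\sigma_l$, $l\ge1$. Each integer lies in at most $s+1$ such intervals, so the claim follows by summing over $k$.

\medskip\noindent
(ii) Given $\cF_{\tau_j}$, the index $j$ is quiet with probability at most $1/2$. To prove this, fix the cube $Q$ at which $\tau_j$ stops, and rescale so that it has level $0$. We may assume that $j$ is quiet at some point of $Q$. Let $c_k$ be the value of $P_0a_k$ at the center of $Q$. Call a pair $(n,z')$ with $n\ge0$ {\it irregular} if $|P_{n+s}a_k(z')-c_k|>2^{-s}$ for some $k$. For small $\varsigma>0$ put
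$$
\rho(z):=\varsigma\vee\sup_{(n,z')\text{ irregular}}(2^{-n}-|z-z'|),\qquad\Psi:=\min(1,\rho_{j+1}/\rho).
$$
Then $\rho\le1/2$ within distance $2^{s-1}$ of $Q$, and $|\Psi(z')-\Psi(z)|\le C|z'-z|/\rho(z)$. If $j$ is quiet at $z\in Q$, then $\rho(z)\le\varsigma\vee2^{-\tau_{j+1}(z)}$, so $\Psi(z)=1$ for small $\varsigma$. It therefore suffices to show that $\Psi$ has mean at most $1/2$ on $Q$.

Let $z_0\in Q$ and $\mu=P_0(z_0,\cdot)$. By \eqref{tight}, $\mu(\Psi)\le1/10$. With $H_k:=\p_k^2R_0^c\Psi$,
\begin{equation}\label{TV}
\mu(\Psi)-R_0^c\Psi(z_0)=\sum_k\mu\big((a_k-c_k)H_k\big).
\end{equation}
Let $n(z)$ be the largest $n\ge0$ with $2^{-n}>\rho(z)$, or $0$ if there is none. Write $P_z:=P_{n(z)+s}(z,\cdot)$. Stop the diffusion successively at exponential times whose rate is $\lambda_{n(z)+s}-1$, where $z$ is the position at the previous stop. This gives a probability measure $\nu$ with $\mu=\int P_z\,\nu(\dif z)$. We claim that, for each $z$, there is a number $\bar H_k(z)$ with
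\begin{equation}\label{Hbar}
P_z|H_k-\bar H_k(z)|\le L^C2^{-s/4}.
\end{equation}

Put $n':=n(z)+s/2$, and split $H_k=\p_k^2R^c_{n'}\Psi+\p_k^2(R_0^c-R_{n'}^c)\Psi$. Since $|\Psi-\Psi(z)|\le C2^{-s/2}2^{n'}|\cdot-z|$, Lemma \ref{L22} bounds the $L^1(P_z)$-norm of the first term by $L^C2^{-s/2}2^{s/m^2}$. The second term has $\frac12$-H\"older seminorm at most
$$
Cm\int_0^\infty\min(1,\lambda_{n'}t)\,t^{-5/4}\dif t\le Cm2^{n'/2}.
$$
Taking $\bar H_k(z)$ to be its value at $z$, we obtain \eqref{Hbar}.

By \eqref{Hbar} and Lemma \ref{L22}, $\|\bar H_k\|_{L^2(\nu)}\le L^C$. If $\rho(z)<1$, then $|P_za_k-c_k|\le2^{-s}$. By Lemma \ref{L21}(i),
$$
\nu(\rho=1)\le2\mu(|\cdot-z_0|>2^{s-2})\le2^{-2s}.
$$
Hence the right side of \eqref{TV} is at most $L^C2^{-s/4}\le1/10$ in absolute value, and $R_0^c\Psi\le1/5$ on $Q$. Since $R_0^c$ is a convolution, the means of $\Psi$ and $R_0^c\Psi$ on $Q$ differ by at most $Cm/K$. This proves (ii).

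\medskip\noindent
(iii) Let $M:=\E[\#\{i>j:\tau_i<\infty\}|\cF_{\tau_j}]$, where we first truncate the sequence after finitely many terms. By (i) and (ii), $M\le\Lambda+\frac12(1+M)$. By Khasminskii's lemma, the normalized $L^p$-norm of $\Sigma$ on every cube of level $0$ is at most $p\Lambda$. Apply Lemma \ref{L21}(ii) with $q=\max(p,m^2)$.
\end{proof}

\section{Finite boxes: Proof of Theorem \ref{Main2}}

Let $q_L:=7+1/\log L$. For given $\sL$ and $w$, let $\sK$ be the least constant such that
\begin{equation}\label{K}
\nor N_n^*(P_nU)\nor_{q_L;n,z}\le\sK\,N_n^+(U;z)\qquad\text{for all }U\in\sC,\ n\ge0,\ z.
\end{equation}
Let $\sK(L)$ be the supremum of $\sK$ over all $V,\sL,w$ as in Section 4.

For each fixed $\sL$, the constant $\sK$ is finite. Indeed, take $n=0$ and $N_0^+(U;z)\le1$. We may subtract $\prod_k\Pi_kU$ from $U$, since this function is annihilated by $\sL$ and by all $\delta^2_{k,y}$. The remainder is locally $\frac12$-H\"older, with local norms at most a constant times $\varpi_{1,z}$. Schauder's estimate bounds $\nabla^2P_0U$ in the same way. This controls $N_1^*$, and \eqref{grow} controls $N_0$.

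\subsection{General sources}

\begin{proposition}\label{P61}
Let $q':=q_L+1/\log L$. For all $f\in\sC$, $n\ge0$ and $z$,
$$
\nor N_n^*(R_nf)\nor_{q_L;n,z}\le\Lambda(1+\sK)\nor\Omega_n^*(f)\nor_{q';n,z}.
$$
\end{proposition}
\begin{proof}
Take the initial scale to be $0$. Write $q=q_L$, $\Omega^*=\Omega_0^*(f)$ and $\Omega^{n}:=\max_{n'\le n}\Omega_{n'}(f)$.

\medskip\noindent
(i) Put $\rho_0:=1$. Given $\rho_j$, let $n_j:=\lceil-\log_2\rho_j\rceil\in[0,\infty]$. Call $(n,z')$ {\it bad} if
$$
n\ge n_j(z')\quad\text{and}\quad N_n(R_{n_j(z')}f;z')>\Lambda_1\Omega^n(z'),
$$
where $\Lambda_1$ is chosen below. With $\sup\emptyset=0$, set
$$
\rho_{j+1}(z):=(10K)^{-1}\sup_{(n,z')\text{ bad}}(2^{-n}-|z-z'|)^+ .
$$
This function is $(10K)^{-1}$-Lipschitz, and $\rho_{j+1}\le\rho_j/8$.

We check \eqref{tight}. Let $2^{-n}\le\rho_j(z_0)\le2^{2-n}$. If $|z-z_0|\le K2^{-n}$ and $\rho_{j+1}(z)>0$, then there is a bad pair $(n'',z')$ with $|z-z'|\le2^{-n''}$ and $n':=n_j(z')\in[n-2,n+1]$. So $z$ lies in the set of Lemma \ref{L44} for $R_{n'}f$, with $t=\Lambda_1/2$. We have $P_n\le16P_{n'}$ for $n-2\le n'\le n$, and $P_n=\frac14P_{n+1}+\frac34P_nP_{n+1}$. Hence Lemmas \ref{L44} and \ref{L21}(i) give \eqref{tight}, for a suitable $\Lambda_1$ of the form $\Lambda$.

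\medskip\noindent
(ii) Let $n$ be finite with $n_j(z)\le n\le n_{j+1}(z)$. If $2^{n-n''}\ge20K$, then $(n'',z)$ is not bad, by the definition of $\rho_{j+1}$. Apply \eqref{grow2} at the largest such $n''$, or \eqref{grow} if that $n''$ is smaller than $n_j(z)$. Together with \eqref{easy}, this gives
\begin{equation}\label{stop}
N_n^+(R_{n_j(z)}f;z)\le\Lambda\Omega^n(z).
\end{equation}
For $n_j\le n<n_{j+1}$, we use the identity
$$
R_0f=R_{n_j}f+\sum_{i<j}\big(1-\lambda_{n_i}/\lambda_{n_{i+1}}\big)P_{n_{i+1}}R_{n_i}f,
$$
with the indices frozen at the point $z$. It shows that
$$
N_0^*(R_0f)\le\Lambda\Omega^*+\sum_i\xi_i,
$$
where $\xi_i:=N_n^*(P_nR_{n'}f)$ on $\cE_{i,n',n}:=\{n_i=n',\,n_{i+1}=n\}$, and $\xi_i:=0$ where $n_{i+1}=\infty$.

\medskip\noindent
(iii) Let $Y\in\sY$ and $\mu=\mu^Y$. On the closure of $\cE=\cE_{i,n',n}$, \eqref{K} and \eqref{stop} give
$$
\nor N_n^*(P_nR_{n'}f)\nor_{q;n,z}\le\Lambda\sK\,\Omega^n(z).
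$$
Let $\cE'$ be the neighbourhood of $\cE$ of radius $4\log(8m)2^{-n}$. Over this distance $\Omega^n$ changes by at most a factor $L^C$. So Lemma \ref{L21}(i) and (iv) give
$$
\mu(\xi_i^q1_\cE)\le(\Lambda\sK)^q\mu\big((\Omega^*)^q1_{\cE'}\big).
$$
On $\cE'$ we have $|n_i-n'|\le1$ and $|n_{i+1}-n|\le1$. For fixed $i$, these sets therefore overlap at most nine times and lie in $\{\Sigma>i\}$. Let $1/p:=1/q-1/q'$, so that $p\le C\log L$. Then
$$
\|\xi_i\|_{L^q(\mu)}\le\Lambda\sK\|\Omega^*\|_{L^{q'}(\mu)}\,\mu(\Sigma>i)^{1/p}\le\Lambda\sK\|\Omega^*\|_{L^{q'}(\mu)}\frac{\|\Sigma\|^2_{L^{2p}(\mu)}}{(i+1)^2}.
$$
Sum over $i$ and use Proposition \ref{P52}.
\end{proof}

\subsection{Induction on the size of the box}

\begin{proposition}\label{P62}
There are $\eps_0,B>0$, depending only on $d$ and $r_0$, such that $\sK(L)\le L^B$ for all $\eps\le\eps_0$ and $L\ge4$.
\end{proposition}
\begin{proof}
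Throughout, let $N_0^+(U;z)\le1$, $v=P_0U$, $\varpi=\varpi_{0,z}$ and $q=q_L$.

\medskip\noindent
(i) There is $C_2=C_2(d,r_0)$ such that, for each fixed $L$, $\sK(L)\le L^{C_2}$ once $\eps$ is small depending on $L$. To see this, let $v^0=(1-\Delta)^{-1}U$. By \eqref{easy}, $\langle U\rangle_{k,n}\le L^C2^{-n}w_k\varpi$. So \eqref{basic} gives $|v^0|_{k,n}\le L^Cw_k\varpi$ for all $n$, and $\nor N_0^*(v^0)\nor_{8;0,z}\le L^C$.

Normalize $\max w=1$. The difference $v-v^0=R_0(\sL-\Delta)v^0$ has a source bounded by $C_L\eps\varpi$. For $\eps$ small depending on $L$, the interior $W^{2,p}$-estimate gives
$$
\|\nabla^2(v-v^0)\|_{L^{16m}(y+[0,1]^V)}\le C_L\eps\varpi(y).
$$
By Morrey's inequality, $N_0^*(v-v^0)\le C_L(M|\nabla^2(v-v^0)|^{2m})^{1/2m}+C_L\eps\varpi$, where $M$ is the local Hardy--Littlewood maximal operator. So Lemma \ref{L21}(ii) gives $\nor N_0^*(v-v^0)\nor_{8;0,z}\le C_L\eps$, and the assertion follows.

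\medskip\noindent
(ii) Let $L$ be large, $\ell:=\lfloor\sqrt L\rfloor$ and $\sK':=1+\sK(\ell)$. We claim that
\begin{equation}\label{MSA}
\sK\le L^C2^s\sK'+L^C2^{-s/4}\sK+\Lambda(1+\sK)\sK'^2e^{-\sqrt\ell/4}.
\end{equation}
By \eqref{two}, $N_n(v)\le L^C2^s\varpi$ for $n\le s$. By \eqref{chain} and Lemma \ref{L21}(i), it suffices to bound $\nor N_s^*(v)\nor_{q;s,z'}$ by $\varpi(z')$ times the right side of \eqref{MSA}, for every $z'$.

Decompose $v$ at $z'$ by Lemma \ref{L43}. Then
$$
v=4^{-s}P_sU+(1-4^{-s})\Big(P_sv_0+\sum_jP_sU_j\Big).
$$
By \eqref{K} and \eqref{easy}, the terms with $U$ and $v_0$ contribute at most $L^C2^{-s/4}\sK\varpi(z')$.

Fix $j$. Let $V':=\{i\in V:|i-j|\le\ell/3\}$ and $\sL':=\sL^{V\setminus V'}$. On functions of $x_{V'}$, this is an $\eps$-operator on a box with at most $\ell$ sites on each side. Let $v':=P_s'U_j$. We mark by a prime the seminorms formed with the weights $w_k':=w_je^{-|k-j|/\sqrt\ell}\le w_k$. Since $40s\le\sqrt\ell$, we have $N_s'^+(U_j)\le CN_s^+(U_j)$. Thus
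\begin{equation}\label{ind}
\nor N_s^*(v')\nor_{q_\ell;s,z'}\le\nor N_s'^*(v')\nor_{q_\ell;s,z'}\le L^C2^s\sK'\varpi(z').
\end{equation}
Furthermore,
$$
P_sU_j=v'+R_sF,\qquad F:=(\sL-\sL')v'.
$$

The function $F$ involves $\p_k^2v'$ only for $|k-j|\ge\ell/3-r_0$, where $w'_k\le w_je^{-\sqrt\ell/4}$. It depends only on the $x_i$ with $|i-j|\le\ell$, where $w_i\ge w_j/e$. For $n\ge s$, we have $v'=P_n'U'$ with $U'=4^{s-n}U_j+(1-4^{s-n})v'$. By \eqref{grow2} and \eqref{easy},
$$
N_n'^+(U')\le L^C\big(N_s'^+(U_j)+N_n'(v')\big).
$$
The diffusion of $\sL$ belongs to $\sY$. So \eqref{K} for $\sL'$, at scale $n$ and at every point, bounds the norms $\|\p_k^2v'\|_{6;n,x}$. We obtain
$$
\Omega_s^*(F)\le L^C\sK'e^{-\sqrt\ell/4}\big(N_s'^+(U_j)+N_s'^*(v')\big).
$$
Since $q_\ell\ge q_L+1/\log L$, Proposition \ref{P61} and \eqref{ind} give
$$
\nor N_s^*(R_sF)\nor_{q;s,z'}\le\Lambda(1+\sK)\sK'^2e^{-\sqrt\ell/4}\varpi(z').
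$$
Summing over $j$ proves \eqref{MSA}.

\medskip\noindent
(iii) Take $A$ so large that the second term of \eqref{MSA} is at most $\sK/4$. The first term is at most $L^{C_3}\sK'$, with $C_3=C_3(d,r_0)$. Put $B:=\max(C_2,2C_3+2)$. There is $L_0(d,r_0)$ such that, if $L\ge L_0$ and $\sK(\ell)\le\ell^B$, the third term is at most $(1+\sK)/4$. Since $\sK<\infty$, increasing $L_0$ if necessary we get $\sK\le4L^{C_3+B/2}+1\le L^B$.

No constant so far depends on $\eps$. We may therefore choose $\eps_0$ so that (i) applies for all $L\le L_0$, and conclude by induction.
\end{proof}

\subsection{Proof of Theorem \ref{Main2}}
It is enough to treat large $L$. The operator $\sL$ may now have a drift. Write $u=R_0^\circ F$, where $R_0^\circ$ is the resolvent of the second order part of $\sL$ and $F:=f+\sum_kb_k\p_ku$.

By \eqref{grow} with constant weights, $|u|_{k,n}\le C2^{n/3}\|F\|_\infty$. Since $|u|\le1$, \eqref{Mar} gives
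$$
\|F\|_\infty\le1+Cm(r^{2/3}\|F\|_\infty+r^{-1}),\qquad 0<r\le1,
$$
and hence $\|F\|_\infty\le L^C$.

Let $\varrho_j:=\dist(j,\Gamma)$, and let $E_j$ set $x_j$ equal to $0$. For $j\notin\Gamma$, the function $R_0^{\{j\}}f$ does not depend on $x_j$. So Corollary \ref{C34} gives $\|u-E_ju\|_\infty\le Ce^{-2\varrho_j}$. By \eqref{Mar} with $r=e^{-6\varrho_j/5}$,
$$
\|\p_k(u-E_ju)\|_\infty\le L^Ce^{-4\varrho_j/5}\quad\text{for all }j,k.
$$
Taking $j=k$ proves the bound on $\p_ku$. The same inequality shows that, for $j\notin\Gamma$, $F$ is within $L^Ce^{-4\varrho_j/5}$ of the function $f+\sum_{k\not\sim j}b_k\p_kE_ju\in\sA_j^0$.

Hence $\Omega_0^*(F)\le L^C$ for the weights $w_j=e^{-\varrho_j/\sqrt L}$. Propositions \ref{P61} and \ref{P62} now give $\nor\p_k^2u\nor_{7;0,z}\le\Lambda w_k$.\qed

\section{The infinite system: Proof of Theorem \ref{Main1}}

Let $\mathbb B_\ell:=\{i\in\Z^d:|i|\le\ell\}$. In this section, constants may also depend on $c_0$ and $\delta_0$.

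\begin{lemma}\label{L71}
Let $\lambda$ be large, $\ell\ge\lambda$ and $\ell':=\ell+\lceil\ell^{3/4}\rceil$. Let $f$ be a Borel function of the coordinates in $\mathbb B_\ell$, with $|f|\le1$. Then there is a Borel function $f'$ of the coordinates in $\mathbb B_{\ell'+r_0}$, with $|f'|\le1$, such that every martingale solution, starting from any point $x$, satisfies
$$
\Big|\E\int_0^\infty\lambda e^{-\lambda t}f(X_t)\dif t-f'(x)\Big|\le\exp\big((\log\ell)^C-\ell^{1/4}/3\big)+C\ell^de^{-\sqrt\lambda/C}.
$$
\end{lemma}
\begin{proof}
Fix $x$, let $V=\mathbb B_{\ell'}$, and put
$$
Y^i_t:=\sqrt{\lambda/a_i(x)}\,(X^i_{t/\lambda}-x_i),\qquad i\in V.
$$
The coefficients of $Y^i$ are $a_i(X)/a_i(x)$ and $b_i(X)/\sqrt{\lambda a_i(x)}$. The second is at most $\eps_0$ in absolute value for large $\lambda$.

Let $\tau$ be the first $t$ such that $|X^j_{t/\lambda}-x_j|\ge\delta_0$ for some $j\in\mathbb B_{\ell'+r_0}$. Exponential supermartingales give $\E e^{-\tau}\le C\ell^de^{-\sqrt\lambda/C}$. By {\bf (H2)}, the first coefficient lies in $[1-\eps_0,1+\eps_0]$ before $\tau$. Continue $Y$ after $\tau$ as a Brownian motion, so that $Y\in\sY$.

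For $i\in\mathbb B_{\ell'-r_0}$, express the two coefficients in the new variables, truncate the first to $[1-\eps_0,1+\eps_0]$, and mollify both at scale $1/n$. Switch off the other sites of $V$. This defines $\eps_0$-operators $\sL_n$ on $V$. Let $f_n$ be the mollification of $f$ in the new variables, and put
$$
u_n:=(1-\sL_n)^{-1}f_n,\qquad f'(x):=\limsup_nu_n(0).
$$
Then $f'$ is a Borel function of the coordinates in $\mathbb B_{\ell'+r_0}$, and $|f'|\le1$.

Let $\alpha^k,\beta^k$ be the coefficients of $Y$, and let $a_k^n,b_k^n$ be those of $\sL_n$. By It\^o's formula up to $\tau$,
$$
|\mu^Y(f_n)-u_n(0)|\le2\E e^{-\tau}+\sum_k\E\int_0^\tau e^{-t}\big|(\alpha^k-a^n_k)\p_k^2u_n+(\beta^k-b_k^n)\p_ku_n\big|\dif t .
$$
By Lemma \ref{L21}(ii), $\mu^Y$ is absolutely continuous, so $\mu^Y(f_n)\to\mu^Y(f)$. For $k\in\mathbb B_{\ell'-r_0}$, the differences of the coefficients tend to zero boundedly and almost everywhere. These terms vanish as $n\to\infty$, by H\"older's inequality and Theorem \ref{Main2}.

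The remaining sites are at distance at least $\ell^{3/4}-r_0$ from $\mathbb B_\ell$. Theorem \ref{Main2}, with $L=2\ell'+1\le5\ell$, bounds their total contribution by the first term in the statement. Finally, replacing $Y$ by the original process after $\tau$ costs at most $2\E e^{-\tau}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
(i) {\it Uniqueness.} Let $t>0$, and let $f$ be a continuous function of finitely many coordinates with $|f|\le1$. Take a large integer $\lambda$ and $N:=\lfloor\lambda t\rfloor$. Starting from $f_0=f$ and $\ell_0=\lambda$, define $f_{k+1}:=f_k'$ and $\ell_{k+1}:=\ell_k'+r_0$ by Lemma \ref{L71}. Since $\ell_{k+1}^{1/4}\le\ell_k^{1/4}+1/2$, we have $\lambda\le\ell_k\le\lambda^5$ for $k\le N$.

Let $T_N$ be the sum of $N$ exponential variables of rate $\lambda$, independent of each other and of $X$. Conditionally on the past at each partial sum, the shifted process is again a martingale solution. Applying Lemma \ref{L71} $N$ times, we find that every solution starting from $x$ satisfies
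$$
|\E f(X_{T_N})-f_N(x)|\le N\Big(e^{(5\log\lambda)^C-\lambda^{1/4}/3}+C\lambda^{5d}e^{-\sqrt\lambda/C}\Big).
$$
As $\lambda\to\infty$, the right side tends to $0$ and $T_N\to t$ in probability. The function $f_N$ does not depend on the solution. So all solutions with the same initial law have the same one-dimensional distributions. Uniqueness in law follows from \cite[Theorem 4.4.2]{EK}.

\medskip\noindent
(ii) {\it Existence and continuity.} Mollify the coefficients at scale $1/n$, and switch off the sites outside $\mathbb B_n$. The resulting systems have solutions. Their laws are tight in the product topology, because the coefficients are uniformly bounded. For each test function, the martingale problem involves only finitely many coordinates. The marginals on those coordinates satisfy Krylov's estimate \cite[Chapter 2]{Kr80} uniformly in $n$, and so do their limits. We may therefore pass to the limit in the martingale problem, which proves existence.

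The same argument shows that every limit point of $\PP_{x^n}$, where $x^n\to x$, is a solution starting from $x$. By (i), it equals $\PP_x$. The strong Markov property follows from well-posedness and \cite[Theorem 4.4.2]{EK}.
\end{proof}

\end{document}
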